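# Stability of the catenoid under finite energy perturbations for the hyperbolic vanishing mean curvature equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge3$ the catenoid is asymptotically stable, in codimension one, under perturbations that are small in an unweighted Sobolev space. No symmetry, compact support or rate of decay is assumed. The stable data form a Lipschitz hypersurface, and their solutions resolve into a moving catenoid and one free wave on each end. All other nearby data leave along the unstable mode. Earlier proofs of stability rest on time decay rates, which are unavailable in this class. Our main tool is a local energy estimate at the neck that has a logarithmic loss and needs only square integrability in time of the perturbation.

## 1. Introduction

A timelike embedding $\Phi$ of an $(n+1)$-manifold in Minkowski space $(\mathbb R^{1+(n+1)},\eta)$ solves the hyperbolic vanishing mean curvature (HVMC) equation if
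$$\Box_{\Phi^*\eta}\Phi=0.\tag{1.1}$$
The catenoid $\mathcal C\subset\mathbb R^{n+1}$ gives a static solution $\mathbb R\times\mathcal C$ with one exponentially growing mode. Its codimension one stability without symmetry was proved by Lührmann–Oh–Shahshahani [LOS] for $n\ge5$, by Oh–Shahshahani [OS] for $n=3$, and by Tang [T] for $n=4$.

These three theorems are stated for compactly supported perturbations, and their proofs need decay that is twice integrable in time. They leave open whether the catenoid survives general small radiation of finite energy, which may keep arriving from infinity forever. A footnote in the introduction of [OS] raises the possibility of weakening the decay assumptions. Both [LOS] and [OS] also leave aside the uniqueness and regularity of the codimension one set. We remove the decay assumptions altogether, with one proof for all $n\ge3$.

**Theorem 1.1 (A rough version).** *Let $n\ge3$ and let $s$ be large. Consider perturbations of the catenoid data whose gradient and velocity are small in $H^{s+1}(\mathcal C)$. This set of data contains a Lipschitz hypersurface with the following properties.*

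1. *Data on the hypersurface give future global solutions of (1.1) that stay uniformly close to the family of boosted and translated catenoids.*
2. *Each of these solutions decomposes, as $t\to\infty$, into a catenoid whose velocity converges, a free wave on each end, and an error tending to zero in energy.*
3. *For data off the hypersurface, the unstable mode reaches a fixed size in finite time.*

The precise statement is Theorem 5.3. It loses one derivative between the data and the uniform bounds. It gives no rate of convergence; finite energy free waves already have none. We do not treat $n=2$, nor the evolution after the exit in (3).

### 1.1. Overall scheme and main difficulties

1. *What replaces decay.* We use only spacetime integrability. The size $b_0(t)$ of the perturbation near the neck lies in $L^2_t$.

2. *Modulation.* We do not impose orthogonality conditions. The position $\xi$ and boost $\ell$ obey a feedback law that damps the zero modes. The Hamiltonian structure gives $\dot\ell\in L^1_t$, whereas $\dot\xi-\ell$ is only in $L^2_t$.

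3. *Low order estimates.* Here derivatives may be lost. We compare the solution with flat waves seen from a moving center, and reduce to finitely many spherical harmonics on the static catenoid.

4. *Trapping.* The top order energy identity contains $\int b_0E_{\rm neck}\,dt$, where $E_{\rm neck}$ is the energy near the neck. Gronwall's inequality fails because $b_0\notin L^1_t$, and the Morawetz estimate degenerates at the neck. We quantize a defining function of the unstable manifold of the actual, time dependent, null geodesic flow to an operator $\Theta$, and use the multiplier
$$\log\frac{\Theta^2+\delta_1^2}{\Theta^2+\delta_0^2}.$$
It shows that frequencies below $h^{-2}$ spend a time $O(\log\frac1h)$ at the neck.

5. *Closing the estimates.* We cut the time axis into $1+O(\epsilon^2\log\frac1h)$ intervals, where $\epsilon$ is the size of the solution. The energy grows by a bounded factor on each, so the total loss is a small power of $h^{-1}$.

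6. *Dimension three.* The failure of the endpoint Strichartz estimate costs one more logarithm on the times when the radiation exceeds a power of $h$. On the other times we use the null structure and a bilinear restriction theorem.

### 1.2. Prior works

Stability of the hyperplane is due to Brendle [Br] and Lindblad [Li]; see also [St] and, for weakly decaying data, [GLY]. The two dimensional catenoid was studied under symmetry in [KL, DKSW]. For semilinear equations, center-stable manifolds in the energy space were constructed in [NS, KNS], among others. Perturbing in a small drift, as in Lemma 3.3(d), follows an idea of Beceanu [Be]. For quasilinear problems with nonlocalized data near a trivial background, see [IPT] and its references.

Logarithmic losses and logarithmic escape functions at hyperbolic trapped sets are known for stationary problems [MMTT, WZ]. Dyatlov [Dy] used a defining function of the unstable manifold to obtain a damped equation. Hintz [Hi] extended this to metrics that converge at a polynomial rate, and Section 6.3 builds on that idea. The local energy estimate of [LT] also assumes a pointwise rate. Estimates with a gradual loss of regularity go back to [BC]. The Darboux transform was introduced into the catenoid problem in [OS].

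### 1.3. Outline of this paper

Section 2 fixes the gauge, Section 3 contains the linear estimates, and Section 4 derives the equations. Section 5 deduces the main theorem from two propositions and proves the first. Section 6 proves the second. The appendix proves the estimates for flat waves.

## 2. Setup of the problem

### 2.1. The Riemannian catenoid

We write $\mathcal C=\{(r(\rho)\omega,z(\rho)):\rho\in\mathbb R,\ \omega\in\mathbb S^{n-1}\}$, where
$$r(0)=1,\quad z(0)=0,\quad z'=r^{1-n},\quad r'^2=1-r^{2-2n},\quad r''=(n-1)r^{1-2n}.$$
The metric is $d\rho^2+r^2d\omega^2$, the unit normal is $\nu=(r^{1-n}\omega,-r')$, and the stability operator is
$$L=\Delta+|\mathrm{II}|^2,\qquad |\mathrm{II}|^2=n(n-1)r^{-2n}.$$
On each end we use the coordinates $y=r\omega$, in which the metric is Euclidean up to $O(r^{2-2n})$.

### 2.2. Notation

For background quantities, a bound $O(r^{-a})$ persists under $\partial_\ell$ and gains $r^{-1}$ with each spatial derivative. We put $\tau=\tanh\rho$. We fix a radial cutoff $\chi$ that vanishes for $r\le3$ and equals $1$ for $r\ge4$.

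For a pair $\Psi=(\psi,p)=(\Psi_1,\Psi_2)$, set
$$D\Psi=(\nabla\psi,p),\qquad\partial\Psi=(\psi/r,\nabla\psi,p),\qquad\|\Psi\|_{j,\sigma}=\|r^\sigma\partial\Psi\|_{H^j}.$$
The corresponding space is $\mathcal H^{j,\sigma}$, and we omit $\sigma$ when it is zero. By Hardy's inequality, $\mathcal H^j=(\dot H^1\cap\dot H^{j+1})\times H^j$. On $\mathbb R^n$ we use the same notation with $\langle y\rangle$ in place of $r$. We regard $\chi\Psi$ as two functions on $\mathbb R^n$, one for each end. Finally,
$$\Omega(\Psi,\tilde\Psi)=\int_{\mathcal C}(\psi\tilde p-p\tilde\psi).$$

### 2.3. Profile and gauge choice

For small $\ell\in\mathbb R^n$, let $\Lambda_\ell$ be the boost with velocity $(\ell,0)$ and let $\mathcal M_\ell=\Lambda_\ell(\mathbb R\times\mathcal C)$. Its ends are the graphs $X^{n+1}=\pm q_\ell(X'-X^0\ell)$, where
$$q_\ell=z(\infty)-\frac{|y|_\ell^{2-n}}{n-2}+O(r^{4-3n}),\qquad|y|_\ell^2=|y|^2+\frac{(\ell\cdot y)^2}{1-|\ell|^2}.\tag{2.1}$$
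Define a cross section $F_\ell:\mathcal C\to\mathcal M_\ell$ and a transversal vector field $N_\ell$ by
$$\begin{aligned}F_\ell&=\Lambda_\ell(0,\mathrm{id}),&N_\ell&=\Lambda_\ell(0,\nu)&&(r\le2),\\F_\ell&=(0,y,\pm q_\ell(y)),&N_\ell&\parallel\partial_{X^{n+1}}&&(r\ge3).\end{aligned}$$
In between, interpolate $N_\ell$ and the first $n+1$ coordinates of $F_\ell$ with a radial cutoff. Normalize $N_\ell$ so that its normal component is $1$. These choices are smooth in $\ell$ and $O(n)$-equivariant.

We look for solutions of the form
$$\Phi(t,\cdot)=(t,\xi(t),0)+F_{\ell(t)}+\psi(t,\cdot)N_{\ell(t)},\qquad\xi(0)=\ell(0)=0,\tag{2.2}$$
and abbreviate $d=\dot\xi-\ell$ and $k=\dot\ell$.

Let $\mathcal L$ be minus the area density of $\Phi$ relative to $dt\,d\mathrm{vol}_{\mathcal C}$, and let $P=\partial\mathcal L/\partial\psi_t$. Then $P$ is the area density of the slice $\Phi(t,\mathcal C)$ times $\eta(\mathbf T,N_\ell)$, where $\mathbf T$ is the future unit normal of the slice inside the hypersurface. Thus $P$ depends only on the slice and on the tangent spaces along it.

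Let $P_\ell$ be the value of $P$ for the slice $F_\ell$ of $\mathcal M_\ell$. Our unknown is
$$\Psi=(\psi,p),\qquad p=P-P_\ell.$$
The values $\Psi(0)$ parametrize the Cauchy data in $\{X^0=0\}$ near those of the catenoid.

## 3. Linear analysis on the catenoid and its ends

### 3.1. Spectral properties

The operator $L$ has exactly one positive eigenvalue $\mu^2$, and it is simple [TZ]. Its normalized eigenfunction $e_\mu$ is radial and decays exponentially. Fix $\theta_0\in C_c^\infty(\{r<2\})$, radial, with $\int\theta_0\,d\rho=1$. Put $\theta^j=c\,\theta_0\omega^j$, with $c$ chosen so that $\langle\theta^i,\nu^j\rangle=\delta^{ij}$ for $1\le i,j\le n$.

**Lemma 3.1.** *A solution of $Lu=0$ that tends to zero at both ends lies in the span of $\nu^1,\dots,\nu^n$. For $\psi\in\dot H^1$,*
$$\|\nabla\psi\|_{L^2}^2\lesssim-\langle L\psi,\psi\rangle+2\mu^2\langle\psi,e_\mu\rangle^2+|\langle\psi,\theta\rangle|^2.\tag{3.1}$$

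*Proof.* Separate variables, and let $l$ be the degree of the spherical harmonic. For $l=0$, the odd solution $r'$ and the even solution $r^{2-n}-zr'$ have nonzero limits. For $l=1$, one solution is $r^{1-n}$ and the other grows. For $l\ge2$, a decaying solution is $O(r^{2-n-l})$, and the maximum principle for its quotient by $r^{1-n}$ shows that it vanishes.

The right side of (3.1) is a nonnegative compact perturbation of $\|\nabla\psi\|^2$. It has no null vector by the first claim, so it is coercive. ∎

### 3.2. Local decay for one spherical harmonic

**Lemma 3.2.** *Let $H$ be either $\Delta$ on radial functions, or $L$ on functions of a fixed degree $l\ne1$ orthogonal to $e_\mu$. If $\partial_t\Psi=(p,H\psi)+F$ on $[0,T]$ and $K$ is compact, then, uniformly in $T$,*
$$\|\Psi\|_{L^2([0,T]\times K)}\lesssim_{K,l}\|r\Psi(0)\|_{H^4}+\|rF\|_{L^2H^2}.$$

*Proof.* Subtracting $e^{-t}\Psi(0)$, we may assume that the data vanish. Extend $F$ by zero. Since $H\le0$, the resolvent $R=(H+\varsigma^2)^{-1}$ exists for $\operatorname{Im}\varsigma>0$. The Fourier–Laplace transforms are
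$$\hat\psi=R(i\varsigma\hat F_1-\hat F_2),\qquad\hat p=R(i\varsigma\hat F_2-H\hat F_1).$$
By Plancherel's theorem it suffices to prove $\langle\varsigma\rangle\|Rg\|_{L^2(K)}\lesssim\|rg\|_{L^2}$.

Conjugation by $r^{(n-1)/2}$ turns $H$ into $\partial_\rho^2$ plus an integrable potential. A Neumann series therefore gives the bound for large $|\varsigma|$.

Suppose it fails for bounded $\varsigma$. Then there are $\varsigma_i\to\varsigma$ and $u_i=R(\varsigma_i)g_i$ with $\|rg_i\|_{L^2}\to0$ and $\|r^{-2}u_i\|_{H^2}=1$. The limit $\varsigma$ is real. On each end,
$$\chi u_i=R_0(\varsigma_i)(\chi g_i+\mathcal Ku_i),$$
where $R_0$ is the Euclidean resolvent and $\mathcal K$ is a second order operator with coefficients $O(r^{-4})$. By the limiting absorption principle [Ag, JK], $R_0:\langle y\rangle^{-1}L^2\to\langle y\rangle^{3/2}H^2$ is continuous up to the real axis.

Hence $r^{-3/2}u_i$ is bounded in $H^2$. By Rellich's theorem and the equation, a subsequence converges in $r^2H^2$ to some $u\ne0$ with $(H+\varsigma^2)u=0$ and $\chi u=R_0(\varsigma)\mathcal Ku$.

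If $\varsigma\ne0$, then $r^{(n-1)/2}u\sim c_\pm e^{i\varsigma|\rho|}$. Constancy of the Wronskian with $\bar u$ forces $c_\pm=0$, so $u=0$. If $\varsigma=0$, then $u$ tends to zero at both ends, so $u=0$ by Lemma 3.1 or the maximum principle. This is a contradiction. ∎

### 3.3. Flat waves seen from a moving center

On $\mathbb R^n$, let $\mathcal A^\flat\phi=(\phi_2,\Delta\phi_1)$ and consider
$$\partial_t\phi=\mathcal A^\flat\phi+v(t)\cdot\nabla\phi+f,\qquad|v|\le\tfrac12.\tag{3.2}$$
Put $Q(\phi)=|\nabla\phi_1|^2-\phi_2^2$. For $n=3$, let $\mathcal Ru(\varrho,\omega)=\int_{y\cdot\omega=\varrho}u$ be the Radon transform and set
$$\mathcal O\phi=(\partial_\varrho\mathcal R\phi_2-\partial_\varrho^2\mathcal R\phi_1)|_{\varrho=0}.$$
For $n\ge4$ set $\mathcal O=0$. Define
$$\begin{aligned}\|\phi\|_{LE^j}&=\|\phi\|_{L^2\mathcal H^{j,-3/4}}+\|\mathcal O\phi\|_{L^2_{t,\omega}},\\\|\phi\|_{S^j}&=\|\phi\|_{L^\infty\mathcal H^j}+\|\phi\|_{LE^j}+\|D\phi\|_{L^{8/3}W^{j,8}},\\\|f\|_{N^j}&=\inf_{f=f'+f''+f'''}\big(\|f'\|_{L^1\mathcal H^j}+\|f''\|_{L^2\mathcal H^{j,5/4}}+\|Df'''\|_{L^{4/3}W^{j,4/3}}\big).\end{aligned}$$

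**Lemma 3.3.** *There is an integer $j_0=j_0(n)\ge n$ such that the following hold on any interval $[0,T]$, with $\mathcal D=\|\phi(0)\|_{j+j_0}+\|f\|_{N^{j+j_0}}$.*

*(a) $\|\phi\|_{S^j}\lesssim\mathcal D$.*

*(b) If $n\ge4$, then $\|D\phi\|_{L^2W^{j,\infty}}\lesssim\mathcal D$. If $n=3$, then $\|D\phi\|_{L^qW^{j,\infty}}\lesssim(q-2)^{-1/2}\mathcal D$ for $2<q\le3$.*

*(c) If $n=3$, there are $q_1>2>q_2>1$ with $\frac1{q_1}+\frac1{q_2}>1$ such that $\|Q(\phi)\|_{L^{q_1}W^{j,q_2}}\lesssim\mathcal D^2$.*

*(d) Let $G_vf$ be the solution with zero data. The norm of $G_v-G_0:L^2\mathcal H^{j+j_0,5/4}\to LE^j$ tends to zero with $\|v\|_{L^\infty}$, uniformly in $T$.*

The proof is in the appendix.

## 4. Derivation of equations for $\Psi$, $\xi$ and $\ell$

### 4.1. First order formulation

**Lemma 4.1.** *For small $\ell,d,k,\partial\Psi$, equation (1.1) for (2.2) is equivalent to*
$$\partial_t\Psi=\mathcal A_\ell\Psi+\chi\,d\cdot\nabla\Psi-d\cdot Z_\ell-k\cdot Y_\ell+\mathcal N+\mathcal N^\flat(\chi\Psi),\tag{4.1}$$
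*where the terms have the following properties.*

*(a) $\mathcal A_0\Psi=(p,L\psi)$, and $\mathcal A_\ell=\sqrt{1-|\ell|^2}\,\mathcal A_0$ for $r\le2$. The difference $(\mathcal A_\ell-\mathcal A_0-\chi\ell\cdot\nabla)\Psi$ has the form $(G_1,\operatorname{div}G_2+G_3)$, with $G$ linear in $\partial\Psi$ and coefficients $O(|\ell|r^{-4})$.*

*(b) $\mathcal N$ has the same form, with a smooth $G(y,\ell;d,k,\partial\Psi)$ that vanishes to second order at $(d,k,\partial\Psi)=0$. This $G$ and all its derivatives are $O(r^{1-n})$.*

*(c) $\mathcal N^\flat(\phi)=\big((W-1)\phi_2,\ \operatorname{div}((W^{-1}-1)\nabla\phi_1)\big)$, where $W^2=1+Q(\phi)/(1+\phi_2^2)$.*

*(d) $\partial Z_\ell=O(r^{-n})$, $\partial Y_\ell=O(r^{1-n})$, $Z_0^j=(\nu^j,0)$ and $Y_0^j=(0,\nu^j)$. Also $\Omega(Z^j_\ell,\mathcal A_\ell\,\cdot)=0$ and $\Omega(Z_\ell^i,Z_\ell^j)=0$.*

*(e) The linearizations in $\Psi$ of $\mathcal A_\ell\Psi$, $\mathcal N$ and $\mathcal N^\flat(\chi\Psi)$ have principal parts of the form*
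$$V\mapsto\big(\alpha V_2+\beta\cdot\nabla V_1,\ \operatorname{div}(\beta V_2+\gamma\nabla V_1)\big),\qquad\gamma\text{ symmetric}.\tag{4.2}$$
*The principal part $\mathcal B_\ell$ of $\mathcal A_\ell$ is the Hamiltonian form of the wave equation on $\mathcal M_\ell$.*

*Proof.* Since $N_\ell$ is transversal, (1.1) is the Euler–Lagrange equation of $\mathcal L$ in $\psi$. The Legendre transform in $\psi_t$ gives a Hamiltonian system that depends smoothly on the parameters $(\ell,d,k)$. Its right side vanishes at $(d,k,\Psi)=0$. We define $\mathcal A_\ell,Z_\ell,Y_\ell$ by its linear part.

Thus $\mathcal A_\ell$ is a Hamiltonian form of the Jacobi equation of $\mathcal M_\ell$. For $r\le2$ the induced metric is $-(1-|\ell|^2)dt^2+g_{\mathcal C}$, and $N_\ell$ is the unit normal. This gives the first sentence of (a).

For $r\ge3$, let $u$ be the height of the graph and $\varpi$ its conjugate momentum. The system reads
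$$(\partial_t-\dot\xi\cdot\nabla)u=W\varpi,\qquad(\partial_t-\dot\xi\cdot\nabla)\varpi=\operatorname{div}(W^{-1}\nabla u),\qquad W^2=\frac{1+|\nabla u|^2}{1+\varpi^2}.$$
The background values of $(\nabla u,\varpi)$ are $O(r^{1-n})$. Up to orientation, the deviations of $(u,\varpi)$ from the background are $(\psi,p)$ times factors $1+O(r^{2-2n})$. Taylor expansion gives (a), (b), (c) and the decay in (d). Both the full system and the flat system are Hamiltonian, which gives (e).

Next, represent the solution $\mathcal M_\ell$ using a constant $\ell$ and $\xi=t\ell+\epsilon\xi_1(t)$. By the geometric description of $P$, the resulting $\Psi(t)$ depends only on $\epsilon\xi_1(t)$. Insert it in (4.1) and differentiate at $\epsilon=0$. Since $\xi_1$ is arbitrary, we get $\Psi=-\epsilon\xi_1\cdot Z_\ell+O(\epsilon^2)$ and $\mathcal A_\ell Z_\ell=0$. This identifies $Z_0$ and gives $\Omega(Z_\ell,\mathcal A_\ell\,\cdot)=0$.

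Likewise, representing $\mathcal M_0$ with $\xi=0$ and a small $\ell(t)$ gives $\Psi=(0,-\ell\cdot\nu)+O(|\ell|^2)$, which identifies $Y_0$. Finally, $\Omega(Z^i_\ell,Z^j_\ell)$ is an antisymmetric matrix invariant under the stabilizer of $\ell$ in $O(n)$, so it vanishes. ∎

### 4.2. Modulation equations and the unstable mode

We close the system by the feedback law
$$\dot\xi^j-\ell^j=\langle\psi,\theta^j\rangle,\qquad\dot\ell^j=\Omega(Z^j_\ell,\Psi).\tag{4.3}$$
Both right sides are bounded linear functionals on $\mathcal H^0$.

Fix $s=2m-1$, with $m$ large depending on $n$. By (e), the system (4.1), (4.3) is a symmetrizable hyperbolic system for $\partial\Psi$ coupled to an ODE. The standard local theory [Ka] gives existence, uniqueness and continuous dependence in $\mathcal H^{s+1}$. It also gives continuation, with persistence of regularity, as long as $\|\Psi\|_s+|\ell|$ stays small. We may therefore assume smoothness when proving a priori estimates.

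Set
$$a_\pm=\langle p\pm\mu\psi,e_\mu\rangle,\qquad b_0(t)=\|\Psi(t)\|_{s,-3/4}+|k(t)|.$$
Then $|d|+|\dot d|\lesssim b_0$. If $\|\Psi\|_s+|\ell|\le X\ll1$, then
$$\dot k=-\big(\|\nu^1\|_{L^2}^2+O(X)\big)k+O(b_0^2),\qquad\dot a_\pm=\pm\mu a_\pm+O(Xb_0).\tag{4.4}$$
To see the first equation, differentiate (4.3). By (d), the terms $\mathcal A_\ell\Psi$ and $d\cdot Z_\ell$ drop out. The drift term and the nonlinear terms are $O(b_0^2)$ after one integration by parts. The second equation follows by pairing (4.1) with $e_\mu$, since $\nu^j\perp e_\mu$.

For $n=3$ the functional $\Omega(Z_\ell,\cdot)$ is not bounded by the weighted local energy. This is the reason for introducing $\mathcal O$.

**Lemma 4.2.** *For $\phi$ on $\mathbb R^n$ and $|i|\le1$,*
$$|\partial_\ell^i\Omega(Z_\ell,\chi\phi)|\lesssim\|\phi\|_{2,-3/4}+\|\mathcal O\phi\|_{L^2_\omega}.$$

*Proof.* For $n\ge4$ use Cauchy–Schwarz and $r^{7/4-n}\in L^2$.

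Let $n=3$ and $c_\ell=|y|_\ell^{-1}$. By (2.1), $Z^j_\ell$ equals $\pm\partial_j(c_\ell,-\ell\cdot\nabla c_\ell)$ up to terms smaller by $r^{-4}$. Modulo $O(\|\phi\|_{2,-3/4})$, the functional is therefore
$$\pm\int\partial_jc_\ell\,(\phi_2-\ell\cdot\nabla\phi_1)\,dy.$$
The Fourier transform of $c_\ell$ is a multiple of $(|\zeta|^2-(\ell\cdot\zeta)^2)^{-1}$. Hence $c_\ell$ is a multiple of
$$\int_{\mathbb S^2}\frac{\delta(y\cdot\omega)}{1-(\ell\cdot\omega)^2}\,d\omega.$$
So the functional is an average, with weights smooth in $\ell$, of $\partial_\varrho\mathcal R\phi_2$ and $\partial_\varrho^2\mathcal R\phi_1$ at $\varrho=0$. Up to sign, these are the odd and even parts of $\mathcal O\phi$. ∎

## 5. Bootstrap argument

### 5.1. The bootstrap assumption and its improvement

For a solution on $[0,T]$, put $\phi=\chi\Psi$, $s_1=s-2j_0$ and
$$X_j=\|\Psi\|_{L^\infty\mathcal H^j}+\|\Psi\|_{L^2\mathcal H^{j,-3/4}},\qquad X=X_s+\|D\phi\|_{L^{8/3}W^{s_1,8}}+\|k\|_{L^1}.$$
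The bootstrap assumption is that $X$ is small. Note that $|\ell|+\|b_0\|_{L^2\cap L^\infty}\lesssim X$. All constants below are independent of $T$.

**Proposition 5.1.** *For every $\delta>0$, if $X$ is sufficiently small, then*
$$X_0+\|D\phi\|_{L^{8/3}W^{s_1,8}}+\|k\|_{L^1}\le\delta X+C_\delta\big(\|\Psi(0)\|_s+|a_+(T)|\big).\tag{5.1}$$
*Moreover, $\phi$ solves (3.2) with $v=\dot\xi$ and $\|f\|_{N^{s-2}}\lesssim X$.*

**Proposition 5.2.** *If $X$ is sufficiently small, then for every $\delta>0$,*
$$X_s\le\delta X+C_\delta\big(\|\Psi(0)\|_{s+1}+X_0\big).$$

Together they give, for small $X$,
$$X\lesssim\|\Psi(0)\|_{s+1}+|a_+(T)|.\tag{5.2}$$

### 5.2. Precise statement of the main theorem and its proof

Let $E_+=(e_\mu,\mu e_\mu)/2\mu$, so that $a_+(E_+)=1$.

**Theorem 5.3.** *Let $n\ge3$ and let $s$ be a sufficiently large odd integer. There are $\epsilon_0>0$ and a real function $\mathfrak b$ on*
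$$B=\{\Psi_0\in\mathcal H^{s+1}:a_+(\Psi_0)=0,\ \|\Psi_0\|_{s+1}\le\epsilon_0\}$$
*satisfying*
$$|\mathfrak b(\Psi_0)|\lesssim\|\Psi_0\|_{s+1}^2,\qquad|\mathfrak b(\Psi_0)-\mathfrak b(\tilde\Psi_0)|\le\|\Psi_0-\tilde\Psi_0\|_0,$$
*with the following properties. Let $\Psi_0\in B$ and $|a|\le\epsilon_0$, and consider the solution (2.2), (4.3) of (1.1) with data $\Psi_0+aE_+$.*

1. *If $a=\mathfrak b(\Psi_0)$, the solution exists for all $t\ge0$, and $X\lesssim\|\Psi_0\|_{s+1}$ on $[0,\infty)$.*
2. *In that case $\ell$ and $\dot\xi$ converge to a common limit, and $\|\psi(t)\|_{L^\infty}\to0$. There are finite energy solutions $u^\pm$ of the free wave equation on $\mathbb R^{1+n}$ such that, with $\phi^\pm$ the parts of $\phi$ on the two ends,*
$$\|(1-\chi)\Psi(t)\|_0+\sum_\pm\big\|\phi^\pm(t,\cdot-\xi(t))-(u^\pm,\partial_tu^\pm)(t)\big\|_{\dot H^1\times L^2}\longrightarrow0.$$
3. *If $a\ne\mathfrak b(\Psi_0)$, then $a_+$ reaches $\epsilon_0\operatorname{sgn}(a-\mathfrak b(\Psi_0))$ in finite time.*

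*Proof. Step 1: Shooting.* By (5.2) and continuity, the solution exists and satisfies $X\lesssim\epsilon_0$ as long as $|a_+|\le\epsilon_0$. During this time $|\dot a_+-\mu a_+|\lesssim\epsilon_0^2$, so $a_+$ crosses $\pm\epsilon_0$ transversally.

The sets of $a\in[-\epsilon_0,\epsilon_0]$ for which $a_+$ first reaches $\epsilon_0$, respectively $-\epsilon_0$, are therefore relatively open, disjoint and nonempty. Some $a$ lies in neither, and its solution is global.

For this solution, integrating (4.4) from infinity gives $a_+(t)\to0$ and $|a|\lesssim X^2$. Letting $T\to\infty$ in (5.2) gives $X\lesssim\|\Psi_0\|_{s+1}$.

*Step 2: Uniqueness and the Lipschitz bound.* Take two such global solutions. Let $\Upsilon$ be the difference of their $\Psi$'s, and let a bar denote the difference of any other quantity. Put
$$M(t)=\|\Upsilon\|_0+|\bar\ell|,\qquad M=\sup_te^{-\mu t/2}M(t)<\infty.$$
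By Lemma 4.1,
$$\partial_t\Upsilon=\mathcal B'\Upsilon+(0,|\mathrm{II}|^2\Upsilon_1)-\bar d\cdot Z_0-\bar k\cdot Y_0+O_{\mathcal H^0}(\epsilon_0M(t)).$$
Here $\mathcal B'$ has the form (4.2), with coefficients $O(\epsilon_0)$-close in $C^1_{t,y}$ to those of $\mathcal B_0$. Also $\bar k=\Omega(Z_0,\Upsilon)+O(\epsilon_0M(t))$.

Integrate the resulting ODEs for $\Omega(Z_0,\Upsilon)$, $\bar\ell$ and $\bar a_-$ forward, and the one for $\bar a_+$ backward. This gives
$$|\bar k|+|\bar\ell|+|\bar a_-|\lesssim e^{\mu t/2}\big(\|\Upsilon(0)\|_0+\epsilon_0M\big),\qquad|\bar a_+|\lesssim e^{\mu t/2}\epsilon_0M.\tag{5.3}$$
Since $L\nu^j=0$, the energy
$$\mathcal E=\int\alpha\Upsilon_2^2+2\Upsilon_2\,\beta\cdot\nabla\Upsilon_1+\gamma(\nabla\Upsilon_1,\nabla\Upsilon_1)-|\mathrm{II}|^2\Upsilon_1^2$$
obeys $|\dot{\mathcal E}|\lesssim\epsilon_0M(t)^2+|\bar k|M(t)$. Hence
$$\mathcal E\lesssim e^{\mu t}\big(\|\Upsilon(0)\|_0M+\epsilon_0M^2\big).$$
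The same bound holds for $\|\Upsilon_2\|_{L^2}^2$, by (5.3) and the fact that $L$ has only one positive eigenvalue. It then holds for $|\bar d|^2$, because $\partial_t\bar d=-\bar d+\langle\Upsilon_2,\theta\rangle+O(\epsilon_0M(t))$. Finally it holds for $\|\nabla\Upsilon_1\|_{L^2}^2$, by (3.1).

Thus $M\lesssim\|\Upsilon(0)\|_0$, and (5.3) gives $|\bar a_+(0)|\lesssim\epsilon_0\|\Upsilon(0)\|_0$. So the value $a=\mathfrak b(\Psi_0)$ of Step 1 is unique and satisfies the Lipschitz bound. Assertion (3) follows because the intervals on either side of $\mathfrak b(\Psi_0)$ are connected.

*Step 3: Scattering.* Since $k\in L^1$, the boost $\ell$ converges. The local energy of $\Psi$ is integrable and Lipschitz in time, so it tends to zero. Hence $d\to0$.

The $N^{s-2}$ norm on $[T,\infty)$ of the source for $\phi$ tends to zero as $T\to\infty$. By Lemma 3.3(a), the homogeneous solutions of (3.2) that agree with $\phi$ at time $T$ form a Cauchy family in energy, and their limit is asymptotic to $\phi$. After translation by $\xi(t)$, this limit is a free wave. Its data lie in $\mathcal H^{s_1}$, so its first component tends to zero uniformly, by density. Hence $\|\psi(t)\|_{L^\infty}\to0$. ∎

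### 5.3. Proof of Proposition 5.1

Call a quantity *negligible* if, for every $\delta$, it is bounded by the right side of (5.1) once $X$ is small. For example, $X^2$ is negligible. So is any quantity that, for every $\delta$, is at most $\delta X$ plus a negligible one.

*Step 1: The parameters.* By (4.4), $\|k\|_{L^1\cap L^\infty}$ and $\|a_\pm\|_{L^2}$ are negligible. For $a_+$ we integrate backward from $T$.

*Step 2: The ends.* Write (4.1) as $\partial_t\Psi=\mathcal A_0\Psi-d\cdot Z_0+\mathcal F$. Then $\phi$ solves (3.2) with $v=\dot\xi$ and $f=f^0+f^1$, where
$$f^0=(\chi\mathcal A_0-\mathcal A^\flat\chi)\Psi-\chi\,d\cdot Z_0,\qquad f^1=\chi\mathcal F-\dot\xi\cdot\nabla\phi.$$
Since $r^{5/4-n}\in L^2$, we have $\|f^0\|_{s-2,5/4}\lesssim\|\Psi\|_{s-1,-2}$. The terms of $f^1$ are estimated as follows.

- The term $k\cdot Y_\ell$ is $O(\|k\|_{L^1})$ in $L^1\mathcal H^{s-1}$.
- We have $\|\mathcal N\|_{s-1}\lesssim b_0^2$, because $r^{1-n}\le r^{-3/2}$ and $r^{1-n}\in L^2$.
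- The cubic term obeys $\|D\mathcal N^\flat\|_{L^{4/3}W^{s-1,4/3}}\lesssim\|D\phi\|_{L^{8/3}W^{s_1,8}}^2\|D\phi\|_{L^\infty H^s}\lesssim X^3$.
- The other terms carry a factor $\ell$ or $\dot\xi$ and are $O(X^2)$ in $L^2\mathcal H^{s-1,5/4}$.

This proves the last sentence of the proposition. Lemma 3.3(a) now gives
$$\|\phi\|_{S^{s_1}}\lesssim\|\Psi\|_{L^2\mathcal H^{s-1,-2}}+\text{negligible}.$$
The fundamental theorem of calculus also gives
$$\sup_t\|(1-\chi)\Psi\|_0^2\lesssim\|\Psi(0)\|_0^2+X\|\Psi\|_{L^2\mathcal H^{s-1,-2}}.$$
It remains to show that $\|\Psi\|_{L^2\mathcal H^{s-1,-2}}$ is negligible.

By interpolation, this norm is at most $\delta X+C_\delta\|\Psi\|_{L^2H^{-1}(K)}$ for some $K=\{r\le R_\delta\}$. Spherical harmonics of degree at least $l_0$ contribute $O_K(X/l_0)$ to the last norm. So it suffices to show that the component of each fixed degree is negligible in $L^2H^{-1}(K)$.

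*Step 3: Removing the drift.* Put
$$\phi^1=\phi-G_0f^0,\qquad\Psi'=\Psi-\chi\phi^1.$$
By Lemma 3.3(a) and (d), $\|\phi^1\|_{LE^4}$ is negligible. Since $(\partial_t-\mathcal A^\flat)\phi^1=\chi\mathcal F$, we have
$$\partial_t\Psi'=\mathcal A_0\Psi'-d\cdot Z_0+F,\qquad F=(1-\chi^2)\mathcal F+(\mathcal A_0\chi-\chi\mathcal A^\flat)\phi^1.$$
The data $(1-\chi^2)\Psi(0)$ have compact support, and $\|r^3F\|_{L^2H^2}$ is negligible.

Lemma 3.2 now handles every degree $l\ne1$. The component along $e_\mu$ is controlled by $a_\pm$.

*Step 4: Degree one.* We have
$$\Omega(Z_0,\Psi')=k+\Omega(Z_0-Z_\ell,\Psi)-\Omega(Z_0,\chi\phi^1).$$
This is negligible in $L^2_t$, by Lemma 4.2 and the identity $\Psi=(1-\chi^2)\Psi+\chi\phi$.

In this step, let $(\psi,p)$ and $(F_1,F_2)$ denote the coefficients of $\omega^j$ in $\Psi'$ and $F$. Then $\pi=\int p\,d\rho$ is a constant multiple of $\Omega(Z_0^j,\Psi')$.

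Let $\mathsf D=r^{1-n}\partial_\rho r^{n-1}$. The formulas for $r'$ and $r''$ show that $L=\partial_\rho\mathsf D$ in degree one. On the other hand, $\mathsf D\partial_\rho$ is the radial Laplacian and $\mathsf Dr^{1-n}=0$. Define
$$u=\mathsf D\psi,\qquad w=\int_{-\infty}^\rho(p-\pi\theta_0).$$
Then $\dot\pi=\int F_2\,d\rho$, the function $w$ vanishes at both ends, and
$$w_t=u+\int_{-\infty}^\rho(F_2-\dot\pi\theta_0),\qquad u_t=\Delta w+\pi\mathsf D\theta_0+\mathsf DF_1.$$
The integral in the first equation also vanishes at both ends, so Hardy's inequality applies to it. By Lemma 3.2 with $H=\Delta$, both $w$ and $u$ are negligible in $L^2([0,T]\times K)$.

Hence $p=w_\rho+\pi\theta_0$ is negligible in $L^2H^{-1}(K)$. The equation $\dot d=-d+\langle\Psi'_2+F_1,\theta\rangle$ makes $\|d\|_{L^2}$ negligible. Finally, $\psi|_K$ is determined boundedly by $\mathsf D\psi=u$ and $d^j$. ∎

## 6. Local energy decay at the neck and proof of Proposition 5.2

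### 6.1. The commuted equation

For small $h>0$, put
$$j_1=j_0+1,\quad J=(1-h^2\Delta)^{-j_1},\quad\Psi_h=J\Psi,\quad V=\Delta^m\Psi_h,\quad\Lambda=2\log\tfrac1h.$$
We use standard properties of $J$ on a manifold of bounded geometry. For $i\le2j_1$, the operator $J(h\nabla)^i$ is bounded on $r^\sigma W^{j,q}$, $1<q<\infty$, uniformly in $h$. Its commutator with a fixed cutoff is $O(h)$. Our goal is
$$\|V\|_{L^\infty\mathcal H^0}+\|V\|_{L^2\mathcal H^{0,-3/4}}\lesssim h^{-1/2}\big(\|\Psi(0)\|_{s+1}+X\big).\tag{6.1}$$

Let
$$b(t)=\|D\phi\|_{W^{s_1,\infty}}+\|\partial\Psi\|_{W^{s_1,\infty}(r\le4)}.$$
This function is Lipschitz in time. By Proposition 5.1, it obeys the bounds of Lemma 3.3(b) with $\mathcal D\lesssim X$.

For $n\ge4$ let $\kappa\equiv1$. For $n=3$ let
$$\kappa(t)=\big(1-\operatorname{dist}(t,\{b\ge h^K\})\big)_+,$$
where $K$ is a large constant fixed below. Put $b_1=1_{\operatorname{supp}\kappa}\,b^2+|k|$. Then
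$$\int_0^Tb_1\,dt\lesssim X+X^2\Lambda.\tag{6.2}$$
This is clear for $n\ge4$. For $n=3$, the Lipschitz bound and $\|b\|_{L^3}\lesssim1$ give $|\operatorname{supp}\kappa|\lesssim h^{-4K}$. Now apply Hölder's inequality and Lemma 3.3(b) with $q=2+1/\Lambda$.

Let $\mathcal B$ be the principal part of the linearization of $\mathcal A_\ell\Psi+\mathcal N+\kappa\mathcal N^\flat$ at our solution. Its coefficients $(\alpha,\beta,\gamma)$ differ from those of $\mathcal B_\ell$ by a term $\tilde c$. By (4.1), (4.4) and Sobolev embedding,
$$|\nabla^i\tilde c|+|\nabla^i\partial_t\tilde c|\lesssim r^{-5/4}b_0+1_{r\ge3}\,b_1,\qquad i\le m.\tag{6.3}$$
Fix a radial cutoff $\chi_0$ equal to $1$ for $r\le\frac32$ and to $0$ for $r\ge2$.

**Lemma 6.1.** *We have $\partial_tV=\mathcal BV+\chi\,d\cdot\nabla V+f$ with $f=f^a+f^b+f^c+f^d$. Here $f^b$ is supported in $r\ge\frac32$, and*
$$\begin{aligned}\|f^a\|_0&\lesssim b_0(\|V\|_{0,-3/4}+b_0)+b_1(\|V\|_0+X),\\\|f^b\|_{0,3/4}&\lesssim X\|\tau r^{-3/4}\partial V\|_{L^2}+b_0,\\\|f^c\|_{0,3/4}&\lesssim h\|V\|_{0,-3/4}+b_0,\\\|f^d\|^2_{L^2\mathcal H^0}&+\iint|\partial f^d||\partial V|\lesssim X^2.\end{aligned}$$

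*Proof.* Set $f^d=(1-\kappa)\Delta^mJ\mathcal N^\flat$, and apply $\Delta^m$ to the rest of (4.1). The terms that involve only $d$ and $k$, and the terms produced by $|\mathrm{II}|^2\psi$, are $O(b_0)$ in $\mathcal H^{0,3/4}$. They go into $f^c$.

Apart from the principal part, every other term has the form $\mathsf c\,\nabla^i\partial\Psi$, with $i\le2m-1$ in the first component and $i\le2m$ in the second. In a nonlinear term, $\mathsf c$ collects all factors except one with the most derivatives. Together with $4j_1+2$ derivatives, each $\mathsf c$ is of one of two types:

- $\mathsf c=O(r^{-5/4}b_0+b_1)$;
- $\mathsf c=O(Xr^{-2})$, with support in $r\ge2$.

The second type comes from $\mathcal A_\ell$. Its support avoids the neck by Lemma 4.1(a), which is the purpose of the gauge.

Now apply $J$. With $\mathcal B'=\mathcal B+\chi d\cdot\nabla$, we have
$$J\mathcal B'\Delta^m\Psi=\mathcal B'V+J[\mathcal B',J^{-1}]V.$$
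Substitute $\Psi=J^{-1}\Psi_h$ and use the Leibniz rule. The commutator and the preceding terms become sums of
$$J(h\nabla)^{i'}\big(\mathsf c\,\nabla^i\partial\Psi_h\big),\qquad i'\le2j_1,$$
with the same ranges of $i$ and the same types of $\mathsf c$.

Elliptic regularity bounds $\nabla^{2m}\partial\Psi_h$ by $\partial V$, with any of the weights $1$, $r^{-3/4}$, $\tau r^{-3/4}$. The lower order error is $O(X)$ for the first weight and $O(b_0)$ for the others. Terms of the first type therefore go into $f^a$. For the second type, multiply by $1-\chi_0$ to obtain $f^b$. The remaining part is a commutator with $\chi_0$, so it gains a factor $h$ and goes into $f^c$.

It remains to bound $f^d$ when $n=3$. By Lemma 4.1(c) and interpolation between $L^2$ and $L^\infty$,
$$\|\partial f^d\|_{L^{q_2}}\lesssim h^{-2j_1}(1-\kappa)\,b\,\|Q(\phi)\|_{W^{s_1,q_2}},\qquad\|\partial V\|_{L^{q_2'}}\lesssim h^{-2j_1}b^{2/q_2-1}.$$
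Lemma 3.3(c) gives
$$\iint|\partial f^d||\partial V|\lesssim h^{-4j_1}X^2\Big(\int_{b\le h^K}b^{2q_1'/q_2}dt\Big)^{1/q_1'}.$$
The exponent $2q_1'/q_2$ exceeds $2$, and $b\in L^q$ for every $q>2$. So the last factor is $O(h^{cK})$ for some fixed $c>0$. Similarly,
$$\|f^d\|_0\lesssim h^{-2j_1}(1-\kappa)b^2X\le h^{K/2-2j_1}b^{3/2}X.$$
Both bounds suffice once $K$ is large. ∎

### 6.2. Energy and degenerate local energy

**Lemma 6.2.** *On any interval $[t_0,t_1]$,*
$$\begin{aligned}\sup_t\|V\|_0^2+\iint\tau^2r^{-3/2}|\partial V|^2\lesssim\|V(t_0)\|_0^2&+\iint(b_0r^{-3/4}+b_1)|\partial V|^2\\&+\iint(|\partial f|+r^{-3/2}|V_1|)|\partial V|.\end{aligned}$$

*Proof.* On $\mathbb R\times\mathcal C$, put
$$g=\int_0^\rho r^{-3/2},\qquad w=\tfrac12\operatorname{div}(g\partial_\rho)-c\,\tau^2r^{-3/2}.$$
For a solution $u$ of the wave equation,
$$-\frac d{dt}\int u_t(gu_\rho+wu)=\int g'u_\rho^2+\frac{gr'}{r^3}|\nabla_\omega u|^2+c\,\tau^2r^{-3/2}(u_t^2-|\nabla u|^2)+u\nabla w\cdot\nabla u.$$
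For small $c>0$, the first three terms dominate $\tau^2r^{-3/2}|du|^2$ pointwise. Also $\nabla w=O(r^{-2})$.

Let $M=C_0\partial_t+g\partial_\rho$ with $C_0$ large. Transport $(M,w)$ to $\mathcal M_\ell$ by the boost. In the coordinates (2.2), the resulting $M_\ell=O(1)$ and $w_\ell=O(r^{-1})$ are independent of $t$. The pointwise positivity is preserved.

The system $\partial_tV=\mathcal BV$ is the equation $\partial_\mu(G^{\mu\nu}\partial_\nu u)=0$ for $u=V_1$, where
$$G(du,du)=\gamma(\nabla u,\nabla u)-\alpha^{-1}(u_t-\beta\cdot\nabla u)^2.$$
Consider the current
$$G^{\mu\nu}\partial_\nu u\,(M_{\ell(t)}u+w_{\ell(t)}u)-\tfrac12M_{\ell(t)}^\mu G(du,du).$$
Its flux through a slice is a quadratic form in $\partial V$, comparable to $\|V\|_0^2$.

Differentiate this form in time. The contribution of $\mathcal B$ and of the time dependence of the form is computed by the divergence identity. It differs from the one for frozen $\ell$ and $\tilde c=0$ by
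$$O\big(|k|+|\partial_{t,y}\tilde c|+r^{-1}|\tilde c|\big)|\partial V|^2.$$
After integration by parts, the drift $\chi d\cdot\nabla$ contributes $O(|d|)(r^{-1}+|\nabla\tilde c|)|\partial V|^2$. The source contributes $O(|\partial f||\partial V|)$. Now use (6.3). ∎

### 6.3. The estimate at the neck

Give $\mathcal Y=\mathbb R\times\mathbb S^{n-1}$ a warped metric that agrees with that of $\mathcal C$ for $r\le2$ and is a product for large $|\rho|$. Extend $\mathcal B$ from $r\le\frac32$ to $\mathcal Y$ as $\sqrt{1-|\ell|^2}$ times the static wave system, plus the perturbation $\chi_0\tilde c$. One of its two characteristic Hamiltonians is
$$\mathfrak a=\sqrt{\alpha\gamma(\zeta,\zeta)}-\beta\cdot\zeta=|\zeta|+O(X)|\zeta|.$$
We use the uniform pseudodifferential calculus on $\mathcal Y$, with a symmetric quantization $\mathrm{Op}$. Its estimates involve a number of symbol derivatives that depends only on $n$. Symbol bounds below refer to that many derivatives, which (6.3) supplies when $m$ is large.

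**Lemma 6.3.** *There are real symbols $\vartheta(t),e(t)$, homogeneous of degree one and uniformly bounded, with the following properties. The symbol $e$ vanishes for $r\le\frac32$, and*
$$(\partial_t+H_{\mathfrak a+e})\vartheta=-\mathfrak c\,\vartheta$$
*for a uniformly bounded symbol $\mathfrak c$ of order zero. At $\rho=0$ we have $\mathfrak c=\lambda_0+O(X)$ and $\partial_{\zeta_\rho}\vartheta=1+O(X)$, where $\lambda_0=\sqrt{n-1}$.*

*Proof.* On the cosphere bundle, use the coordinates $\rho$, $x=\zeta_\rho/|\zeta|\in(-1,1)$ and $\varpi\in S^*\mathbb S^{n-1}$. For $r\le2$ the flow of $|\zeta|$ is
$$\dot\rho=x,\qquad\dot x=\frac{r'}r(1-x^2),\qquad\dot\varpi=\frac{\sqrt{1-x^2}}r\,\mathcal X,$$
where $\mathcal X$ generates the geodesic flow of the sphere. The graph $x=x_0(\rho)=\operatorname{sgn}(\rho)\sqrt{1-r^{-2}}$ is invariant. It satisfies $x_0'>0$ and $x_0'(0)=\lambda_0$.

A graph $x=x_0+\tilde x(t,\rho,\varpi)$ is invariant under the flow of $\mathfrak a$ precisely when $\tilde x$ solves a first order equation of the form
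$$\Big(\partial_t+x_0\partial_\rho+r^{-2}\mathcal X+\mathcal V+x_0'+\frac{2x_0r'}r\Big)\tilde x=O(X+\tilde x^2).$$
Here $\mathcal V=O(X+|\tilde x|)$ is a vector field. Both $\mathcal V$ and the right side are functions of $(t,\rho,\varpi,\tilde x)$. Solve with $\tilde x(0)=0$. Characteristics leave $\{r\le2\}$ at its boundary, so no boundary condition is needed.

Commute the equation with $\partial_\rho^i$ and with rotation fields. The rotations commute with $\mathcal X$ and span the tangent spaces of $S^*\mathbb S^{n-1}$. In the linear part, each such derivative has damping coefficient at least $(i+1)x_0'>0$. It is forced only by derivatives with smaller $i$ and no larger total order. Integration along characteristics and induction on $i$ give
$$\sup_t\|\tilde x\|_{C^{m-1}}\lesssim X+\sup_t\|\tilde x\|_{C^{m-1}}^2.$$
Thus $\tilde x$ exists on $[0,T]$ and is $O(X)$.

Let $\chi_2(x)$ equal $1$ for $|x|\le0.9$ and vanish near $\pm1$. Set
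$$\vartheta=\zeta_\rho-\chi_0\,\big(x_0+\chi_2(x)\tilde x\big)|\zeta|.$$
Since $|x_0|\le\sqrt3/2$, its zero set is the graph $\Gamma=\{x=\chi_0(x_0+\tilde x)\}$. The field $H_\vartheta$ is tangent to $\Gamma$, and $H_\vartheta\rho=1-x^2$ is bounded below there.

On $\Gamma$, solve
$$H_\vartheta e=(\partial_t+H_{\mathfrak a})\vartheta,\qquad e|_{\rho=0}=0.$$
The right side vanishes for $r\le\frac32$ and for large $|\rho|$. So $e$ vanishes in the first region and is independent of $\rho$ in the second. Extend $e$ off $\Gamma$ using $\chi_2$.

Now $(\partial_t+H_{\mathfrak a+e})\vartheta$ vanishes on $\Gamma$, so it is divisible by $\vartheta$. In the unperturbed case, $\mathfrak c=x_0'+(x+x_0)r'/r$ near the neck. This gives the stated values at $\rho=0$. ∎

Let $\langle\nabla\rangle=(1-\Delta_{\mathcal Y})^{1/2}$, $c_\ell=\sqrt{1-|\ell|^2}$, and
$$A=c_\ell\langle\nabla\rangle+\mathrm{Op}(\mathfrak a+e-c_\ell|\zeta|),\qquad\Theta=\mathrm{Op}(\vartheta).$$
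Write $\mathbf D=\partial_t+i[A,\cdot\,]$. Lemma 6.3 gives
$$\mathbf D\Theta=-(\lambda_0+C_1\tau+C_2)\Theta+C_3,\qquad\|C_1\|+\|C_3\|\lesssim1,\quad\|C_2\|\lesssim X.\tag{6.4}$$
In the rest of this subsection, unlabelled norms are $L^2(\mathcal Y)$ norms or operator norms.

**Lemma 6.4.** *If $(\partial_t+iA)w=g_1+\tau g_2+g_3$ on an interval, then*
$$\begin{aligned}\|w\|_{L^2L^2}\lesssim{}&\Lambda^{1/2}\big(\|w\|_{L^\infty L^2}+\|\tau w\|_{L^2L^2}+\|g_1\|_{L^1L^2}+\|g_2\|_{L^2L^2}\big)\\&+\Lambda\|g_3\|_{L^2L^2}+\|w\|_{L^2H^{-1}}+e^{-\Lambda}\|w\|_{L^2H^1}.\end{aligned}$$

*Proof.* The first order operator $\Theta$ is essentially self-adjoint. Conjugation by a power of $\langle\nabla\rangle$ changes it by a bounded operator. Hence $R_\pm=(\Theta\pm i\delta)^{-1}$ preserves $H^j$ for $|j|\le3$ when $\delta$ is large, which justifies the computations below.

Fix a large $\delta_0$ and put
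$$\delta_1=\delta_0e^\Lambda,\qquad f_\delta=(\Theta^2+\delta^2)^{-1},\qquad\mathcal G=\int_{\delta_0}^{\delta_1}2\delta f_\delta\,d\delta=\log\frac{\Theta^2+\delta_1^2}{\Theta^2+\delta_0^2}.$$
Then $0\le\mathcal G\le2\Lambda$. Since $[\tau,\Theta]$ is bounded, $\|[\tau,R_\pm]\|\lesssim\delta^{-2}$. The identities $2\Theta f_\delta=R_++R_-$ and $2\delta f_\delta=i(R_+-R_-)$ give
$$\|[\tau,\Theta f_\delta]\|\lesssim\delta^{-2},\qquad\|[\tau,\mathcal G]\|\lesssim1.\tag{6.5}$$

*Step 1: Positivity.* By (6.4) and (6.5),
$$\begin{aligned}\langle(\mathbf Df_\delta)w,w\rangle&=-2\operatorname{Re}\langle(\mathbf D\Theta)f_\delta w,\Theta f_\delta w\rangle\\&\ge\lambda_0\|\Theta f_\delta w\|^2-C\|\Theta f_\delta\tau w\|^2-C\delta^{-4}\|w\|^2.\end{aligned}$$
The spectral theorem gives
$$1-\delta_0^2f_{\delta_0}-\delta_1^{-2}\Theta^2\le\int_{\delta_0}^{\delta_1}2\delta\,\Theta^2f_\delta^2\,d\delta\le1.$$
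With $v=\delta_0^2f_{\delta_0}w$ and $\delta_0$ fixed large enough, we obtain
$$\langle(\mathbf D\mathcal G)w,w\rangle\ge\lambda_0\big(\tfrac34\|w\|^2-\langle v,w\rangle\big)-C\|\tau w\|^2-Ce^{-2\Lambda}\|w\|_{H^1}^2.\tag{6.6}$$

*Step 2: The uncertainty principle.* We have $\|v\|\le\|w\|$, $\|\Theta v\|\le\delta_0\|w\|$ and $\|v\|_{H^{-1}}\lesssim\|w\|_{H^{-1}}$.

Let $0\le\iota(\rho)\le1$ be supported in $|\rho|\le\delta_2$ and equal to $1$ near zero. Put $I(\rho)=\int_0^\rho\iota^2$, so that $|I|\le\delta_2$. The principal symbol of $i[\Theta,I]$ is $\iota^2\partial_{\zeta_\rho}\vartheta$. Hence, for small $\delta_2$ and $X$,
$$\tfrac12\|\iota v\|^2\le2\delta_2\|\Theta v\|\|v\|+C_{\delta_2}\|v\|_{H^{-1}}\|v\|.$$
Also
$$\langle v,w\rangle\le\|\iota v\|\|w\|+\|w\|\|(1-\iota)w\|.$$
Fixing $\delta_2\ll1/\delta_0$, we conclude that
$$\langle v,w\rangle\le\tfrac14\|w\|^2+C\|\tau w\|^2+C\|w\|_{H^{-1}}^2.\tag{6.7}$$

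*Step 3: Integration in time.* We have
$$\frac d{dt}\langle\mathcal Gw,w\rangle=\langle(\mathbf D\mathcal G)w,w\rangle+2\operatorname{Re}\langle\mathcal Gw,g_1+\tau g_2+g_3\rangle.$$
For the boundary terms, $g_1$ and $g_3$, use $\|\mathcal G\|\le2\Lambda$. For $g_2$, (6.5) gives $\|\tau\mathcal Gw\|\le2\Lambda\|\tau w\|+C\|w\|$. The lemma follows from (6.6), (6.7) and Cauchy–Schwarz. ∎

To apply the lemma, take a radial cutoff $\chi_1$ supported in $r<\frac32$ and equal to $1$ near the neck. Put
$$V'=\chi_1V,\qquad S=\langle\nabla\rangle+\mathrm{Op}\big(\sqrt{\gamma(\zeta,\zeta)/\alpha}-|\zeta|\big),\qquad w=V'_2-iSV'_1.$$
Since $V$ is real, $\|w\|\approx\|V'\|_0$. Let $F'=\chi_1f+[\chi_1,\mathcal B]V$. Then
$$(\partial_t+iA)w=F'_2-iSF'_1+O_{L^2}\big(b_0\|V'\|_0+\|V'\|_{L^2\times H^{-1}}\big).\tag{6.8}$$
Indeed, the principal symbols cancel by the choice of $S$ and $\mathfrak a$. The operator $\mathrm{Op}(e)$ acts on $w$ as a lower order term, because $e$ vanishes near $\operatorname{supp}\chi_1$. When $\tilde c=0$, the only other error is $c_\ell V_1'$. The errors caused by $\tilde c$ carry a factor $b_0$, by (6.3).

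The cutoff commutator is supported away from $\rho=0$. Up to a lower order term, it therefore contributes a source $\tau g_2$ with $\|g_2\|\lesssim\|\tau r^{-3/4}\partial V\|_{L^2}$. The same bound, up to a lower order term, holds for $\|\tau w\|$. Finally,
$$\chi_1f^b=0,\qquad\|V'\|_{L^2\times H^{-1}}\lesssim b_0,\qquad\|w\|_{H^1}\lesssim h^{-2}b_0=e^\Lambda b_0.\tag{6.9}$$

### 6.4. Proof of Proposition 5.2

Let $c_*>0$ be a small constant. Consider an interval $[t_0,t_1]$ on which
$$\Lambda\int b_0^2\,dt+\int b_1\,dt\le c_*^2.\tag{6.10}$$
On this interval define
$$E=\sup_t\|V\|_0+\|\tau r^{-3/4}\partial V\|_{L^2L^2},\qquad E'=\Lambda^{-1/2}\|V\|_{L^2\mathcal H^{0,-3/4}}.$$
By Lemma 6.1,
$$\int\big(b_0\|V\|_{0,-3/4}+b_1\|V\|_0+\|f^a\|_0\big)dt\lesssim c_*(E+E')+X.$$
Since $\|r^{-3/4}V_1\|_{L^2}\lesssim b_0$, Lemma 6.2 gives
$$E^2\lesssim\|V(t_0)\|_0^2+(c_*+X+h\Lambda)(E+E')^2+\Lambda^{1/2}X(E+E')+X^2.$$
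Lemma 6.4, with (6.8) and (6.9), gives
$$E'\lesssim E+(c_*+h\Lambda)E'+\Lambda^{1/2}X.$$
For small $c_*$, $X$ and $h$, it follows that
$$E+E'\le C_*\big(\|V(t_0)\|_0+\Lambda^{1/2}X\big),$$
with $C_*$ independent of $h$ and of the interval.

By (6.2), $[0,T]$ splits into at most $2+CX^2\Lambda$ intervals satisfying (6.10). Iterating over them loses a factor $\Lambda^Ch^{-CX^2}$, which is $O(h^{-1/2})$ for small $X$. Since $\|V(0)\|_0\lesssim\|\Psi(0)\|_{s+1}$, this proves (6.1).

Write $X_j[\cdot]$ for the norm defining $X_j$. By (6.1) and elliptic regularity,
$$X_{s+1}[\Psi_h]\lesssim h^{-1/2}\big(\|\Psi(0)\|_{s+1}+X\big).$$
Now $\partial_h\Psi_h=2j_1h\Delta(1-h^2\Delta)^{-1}\Psi_h$, and the operator on the right maps $\mathcal H^{s+1,\sigma}$ to $\mathcal H^{s,\sigma}$ uniformly in $h$. Integrating from $0$ to $h$ gives
$$X_s[\Psi-\Psi_h]\lesssim h^{1/2}\big(\|\Psi(0)\|_{s+1}+X\big).$$
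On the other hand, $X_s[\Psi_h]\lesssim h^{-1}X_{s-1}$. Fix $h$ small depending on $\delta$, and interpolate $X_{s-1}$ between $X_s$ and $X_0$. This proves Proposition 5.2. ∎

## Appendix. Proof of Lemma 3.3

Spatial derivatives commute with (3.2), so we suppress the fixed number of derivatives lost. The propagator $U(t,t')$ is the free propagator followed by translation by $\int_{t'}^tv$. Let $B_R=\{|y|\le R\}$ with $R\ge1$.

*Step 1: Homogeneous estimates.* The energy estimate and the $L^{8/3}L^8$ and $L^4L^4$ Strichartz estimates are unaffected by translation. So is the $L^1\to L^\infty$ decay rate $\langle t-t'\rangle^{-(n-1)/2}$. A $TT^*$ argument and Young's inequality give (b), since $\|\langle t\rangle^{-1}\|_{L^{q/2}}\lesssim(q-2)^{-1}$.

Acting on $D\phi$, and composed with the projection onto gradients, the free propagator has a kernel that is homogeneous of degree $-n$ and smooth inside the light cone. Therefore
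$$\|1_{B_R}U(t,t')1_{B_{R'}}\|\lesssim(RR')^{n/2}|t-t'|^{-n}\quad\text{if }|t-t'|\ge8\max(R,R').\tag{A.1}$$
By $TT^*$ again,
$$\|D\phi\|_{L^2L^2(B_R)}\lesssim R^{1/2}\|D\phi(0)\|_{L^2}.\tag{A.2}$$

For $n=3$, the map $\phi\mapsto\mathsf k=\partial_\varrho\mathcal R\phi_2-\partial_\varrho^2\mathcal R\phi_1$ is a multiple of an isometry from $\dot H^1\times L^2$ to $L^2(\mathbb R\times\mathbb S^2)$. It turns (3.2) into the transport equation
$$\big(\partial_t+(1-v\cdot\omega)\partial_\varrho\big)\mathsf k=\mathsf k[f].\tag{A.3}$$
The speed lies in $[\frac12,\frac32]$. Hence the trace $\mathcal O\phi$ at $\varrho=0$ is in $L^2_{t,\omega}$.

The part $\|\langle y\rangle^{-7/4}\phi_1\|_{L^2}$ of the local norm is always controlled by the other parts. For $n\ge4$ this is Hardy's inequality. For $n=3$ it is Hardy's inequality integrated from the origin, since by Radon inversion $\phi_1(0)$ is a multiple of $\int\mathcal O\phi\,d\omega$.

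*Step 2: Sources.* The Christ–Kiselev lemma [CK] states that an integral operator bounded from $L^{q_0}_t$ to $L^q_t$, with Banach space values and $q_0<q$, remains bounded after restriction to $t'<t$. Together with Step 1 and duality, it treats the sources $f'$ and $f'''$, uniformly for $q\ge2$. It also gives the energy and $L^{8/3}L^8$ bounds for $f''$.

For the remaining bounds, decompose $f''$ smoothly into dyadic pieces. Consider a piece $f$ supported in $B_{R'}$.

- The map $Df\mapsto1_{B_R}D\phi$ has norm $O((RR')^{1/2})$ on $L^2L^2$. For $t-t'\ge8\max(R,R')$, integrate (A.1). For the remaining times and $R\ge R'$, the dual of (A.2) bounds the contribution to $\|D\phi(t)\|_{L^2}$ by $R'^{1/2}\|Df\|_{L^2([t-8R,t])L^2}$; square and integrate in $t$. The case $R\le R'$ is dual.

- For $n=3$, $\mathsf k[f]$ is supported in $|\varrho|\le R'$. By (A.3), the map $f\mapsto\mathcal O\phi$ has norm $O(R'^{1/2})$ and involves only $t-t'\le2R'$.

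- For (b) with $n\ge4$, the dispersive estimate bounds the part $t-t'\ge R'^2$ by $R'^{n/2}R'^{3-n}\le R'$. For the other part, split time into intervals of length $R'^2$ and use the $L^1_t$ bound on each. The outputs have bounded overlap, so the constant is again $O(R')$.

- For (b) with $n=3$, split time into intervals of length $R'$, and let $\phi^{(i)}$ be the corresponding solutions. By Huygens' principle and $|v|\le\frac12$, only $O(1)$ of them are nonzero at any point of spacetime. Thus
$$\|D\phi\|_{L^qL^\infty}^2\lesssim\sum_i\|D\phi^{(i)}\|_{L^qL^\infty}^2,$$
which gives the constant $O((q-2)^{-1/2}R'^{1/2})$.

These constants are summable against $R^{-3/4}R'^{-5/4}$. This proves (a) and (b).

*Step 3: Proof of (d).* By the same summability, it suffices to fix $R$ and $R'$. By (A.1) and the second item above, the contribution of $t-t'\ge T_0$ is uniformly small for large $T_0$. For $t-t'\le T_0$, the two propagators differ by a translation of length at most $T_0\|v\|_{L^\infty}$. Their difference is therefore small, at the cost of one derivative.

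*Step 4: Proof of (c).* We use Tao's extension [Tao, Theorem 1.1] of Wolff's theorem [Wo]. Let $u,u'$ be free half waves on $\mathbb R^{1+3}$ with frequencies of size $1$ and $\lambda\ge1$. Assume that their directions of propagation lie within $\pi/8$ of two opposite directions. Then
$$\|uu'\|_{L^{3/2}_{t,y}}\lesssim\lambda^{1/3}\|u(0)\|_{L^2}\|u'(0)\|_{L^2}.$$

Consider the bilinear form of $Q$ on two free waves. Decompose into dyadic frequencies $\lambda,\lambda'$ and into Whitney pairs of sectors at angular distance about $\delta$. Relative to the derivatives of the waves, the symbol of $Q$ is $\pm\frac12|\omega-\omega'|^2$, where $\omega,\omega'$ are the directions of propagation. On each pair this is $\delta^2$ times a finite sum of products of bounded multipliers.

The $L^4$ Strichartz estimate bounds each product in $L^2$ with constant $(\lambda\lambda')^{1/2}$. After a Lorentz transformation and scaling, Tao's theorem bounds it in $L^{3/2}$ with a constant polynomial in $\delta^{-1}$, $\lambda^{\pm1}$ and $\lambda'^{\pm1}$. Interpolate to $L^{q_0}$, with $q_0<2$ close to $2$. Including the factor $\delta^2$, the constant is at most a multiple of
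$$\delta\,(\lambda\lambda')^{1/4}\langle\lambda\rangle\langle\lambda'\rangle.$$
Sum over pairs of sectors by Cauchy–Schwarz, and then over $\delta,\lambda,\lambda'$. This bounds $Q$ in $L^{q_0}_{t,y}$ for data in $\mathcal H^2$.

Interpolation with the trivial $L^\infty L^1$ bound gives exponents $q_1>2>q_2>1$ with $\frac1{q_1}+\frac1{q_2}>1$. Since $q_1>2$, the Christ–Kiselev lemma, applied to each argument in turn, extends the estimate to all three kinds of sources. ∎
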